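# Monodromy-Free Operators of Arbitrary Order and Growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the ordinary differential operators with rational coefficients all of whose eigenfunctions are meromorphic. Those with a given polynomial part and $n$ poles are shown to be the zeros of an explicit vector field on the Calogero–Moser space. When the leading form of the polynomial part has an isolated critical point of Milnor number $\mu$, their number is the number of $\mu$-tuples of partitions of total size $n$. The same method counts the potentials of Bazhanov, Lukyanov and Zamolodchikov and the even elliptic finite-gap potentials. The relationship to Darboux transformations is discussed.

## 1 Introduction

An ordinary differential operator
$$L=\partial^r+u_1(x)\partial^{r-1}+\cdots+u_r(x),\qquad r\ge2, \tag{1}$$
with $u_1$ holomorphic and the other coefficients meromorphic, is said to be *monodromy-free* if for every $\lambda\in\mathbb C$ all solutions of $L\psi=\lambda\psi$ are meromorphic. This is the local condition on which Duistermaat and Grünbaum [DG] based their solution of the bispectral problem in order two. It is an old problem to find all operators with rational coefficients which satisfy it. For Schrödinger operators the answer is known in two cases:

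**Theorem 1.1 [DG, O]:** *Let $\partial^2-u$ be monodromy-free, with $u$ rational. If $u$ vanishes at infinity, the operator is obtained from $\partial^2$ by finitely many Darboux transformations. If $u-x^2$ is bounded at infinity, it is so obtained from $\partial^2-x^2$, up to an additive constant.*

Operators of higher order with coefficients bounded at infinity are treated in [We]. When the coefficients grow, the main source of examples has been Darboux transformation. Kasman and Rothstein [KR] and Bakalov, Horozov and Yakimov [BHY] applied it to polynomials in the generalized Airy operator, and Gibbons and Veselov [GV] to potentials of sextic growth. We know of no classification for any growth faster than quadratic, and Darboux transformations cannot provide one (Section 6.2).

The purpose of this paper is to treat all orders and all rates of growth. Write $L=L_0+L_-$, where $L_0$ has polynomial coefficients and the coefficients of $L_-$ vanish at infinity. We call $L_0$ the *polynomial part* of $L$. If $L$ is monodromy-free, we will see that the coefficient of $\partial^{r-2}$ in $L_-$ is $r(\log\tau)''$ for a monic polynomial $\tau$. We say that $L$ has $n=\deg\tau$ poles. For $r=2$, a term $m(m+1)(x-a)^{-2}$ in the potential thus counts as $m(m+1)/2$ poles.

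Recall from [W2] the Calogero–Moser space
$$\mathcal C_n:=\{(X,Z,v,w)\mid ZX-XZ+I=vw\}/GL_n ,$$
where $X,Z$ are $n\times n$ matrices, $v$ is a column and $w$ is a row. It is a smooth irreducible affine variety of dimension $2n$. The main results are the following.

**Theorem 1.2:** *Let $L_0$ be any operator (1) with polynomial coefficients. The monodromy-free operators with polynomial part $L_0$ and $n$ poles are in bijection with the zeros of the vector field $\xi$ on $\mathcal C_n$ defined by Equation (6) below. Under this bijection $\tau(x)=\det(x-X)$.*

Let $\sigma(x,p)$ be the symbol of $L_0$, and define
$$\sum_{n\ge0}\pi_\mu(n)q^n:=\prod_{k\ge1}(1-q^k)^{-\mu}.$$

**Theorem 1.3:** *Suppose that, for some positive weights of $x$ and $p$, no monomial of $\sigma$ has greater weight than $p^r$, and that the part $\sigma_0$ of top weight has no critical point outside the origin. Let $\mu$ be the number of critical points of $\sigma$, counted with multiplicity. Then there are exactly $\pi_\mu(n)$ monodromy-free operators with polynomial part $L_0$ and $n$ poles, counted with multiplicity. If the terms of lower weight are generic, all multiplicities are one.*

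In particular, every polynomial $V$ of degree $d\ge1$ is the polynomial part of exactly $\pi_{d-1}(n)$ monodromy-free potentials with $n$ poles, counted with multiplicity.

The construction of $\xi$ is local, so it also applies when other singular points are present. Given $h\in\mathbb C^*$ and $n$, call $\ell\in\mathbb C$ *admissible* if
$$\ell+\tfrac12\ne\pm\Big(\frac mj-\frac{hj}2\Big)\quad\text{for all integers }1\le m\le n,\ j\ge1,$$
or if $h=2$ and $\ell\in\mathbb Z$.

**Theorem 1.4:**

1. *Let $f$ be a polynomial of degree $d\ge1$, with $hd\ne2$ and $f(0)=\ell(\ell+1)$ for an admissible $\ell$. The number of potentials*
$$u=x^{-2}f(x^h)-2\partial^2\sum_{i=1}^n\log(x^h-\zeta_i),\qquad \zeta_i\in\mathbb C^*,$$
*which are monodromy-free for $x\ne0$ is $\pi_d(n)$.*
2. *Let $\omega_0,\dots,\omega_3$ be the half-periods of any lattice, and let $\ell_0,\dots,\ell_3$ be admissible for $h=2$. The number of potentials*
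$$u=\sum_{a=0}^3\ell_a(\ell_a+1)\wp(x-\omega_a)+2\sum_{i=1}^n\big(\wp(x-x_i)+\wp(x+x_i)\big),$$
*with no $x_i$ a half-period, which are monodromy-free at the points $\pm x_i$ is $\pi_6(n)$.*

*The points $\zeta_i$ or $x_i$ may coincide. Solutions are counted with multiplicity, and the multiplicities are one for generic $f$ or $\ell_a$.*

For $d=1$, part 1 says that the potentials of [BLZ] are counted by partitions, as predicted there. Conti and Masoero [CM] derived this count, up to some technical points, by showing that for large $\ell$ the poles cluster at the critical points of the potential. We use that idea in Section 5.

For integer $\ell_a$, the potentials in part 2 are the even elliptic finite-gap potentials [GW]. Their numbers $6$ and $27$ for $n=1,2$ agree with Treibich's results [T], and the theorem gives the answer for every $n$.

The other main ingredients are Wilson's description of $\mathcal C_n$ [W2] and its degeneration to the Hilbert scheme of the plane [N]. Operators preserving subspaces of the kind used in Section 2 were studied by Cannings and Holland [CH] and by Berest and Wilson [BW].

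### 1.1 Notation

We write $\partial=d/dx$. Coefficients of operators are written on the left. An operator is called *polar* if its coefficients are rational functions vanishing at infinity. A meromorphic operator with finitely many poles is uniquely the sum of a polar operator and a holomorphic one, its *holomorphic part*. The Hilbert scheme of $n$ points in the $(x,p)$-plane is denoted $\mathrm{Hilb}^n$.

## 2 Lattices and the Operator $K$

We begin with a local lemma. Fix $a\in\mathbb C$, and put $t:=x-a$ and $E_N:=t^N\mathbb C[[t]]$. A *lattice* at $a$ is a subspace $U\subset\mathbb C((t))$ such that $E_N\subset U\subset E_{-N}$ and $\dim U/E_N=N$ for all large $N$.

**Lemma 2.1:** *An operator (1) is monodromy-free at $a$ if and only if it preserves a lattice at $a$. This lattice is unique.*

**Proof:** Put $D:=t\partial$ and write $L=\sum_{j\ge-s}t^j\varphi_j(D)$ with $\varphi_{-s}\ne0$. Then $s\ge r$, $\deg\varphi_{-r}=r$, and $\deg\varphi_j<r$ for $j\ne-r$.

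Suppose $LU\subset U$, and let $S$ be the set of orders of nonzero elements of $U$. If $m$ is the least element of $S$ in a residue class modulo $s$, then $m-s\notin S$, so $\varphi_{-s}(m)=0$. Thus $\varphi_{-s}$ has $s$ roots. This forces $s=r$, so $L$ is Fuchsian at $a$.

For large $N$, the operator $L-\lambda$ maps $E_{N+r}$ bijectively onto $E_N$. The induced map $U/E_{N+r}\to U/E_N$ has kernel of dimension at least $r$. Hence $U$ contains $r$ independent solutions, and these converge by Fuchs's theorem.

Conversely, let $L$ be monodromy-free at $a$. Then $s=r$, and for every $\lambda$ the roots $e_1,\dots,e_r$ of $\varphi_{-r}$ are the orders of the solutions. So they are distinct integers. Their sum is $r(r-1)/2$ because $u_1$ is holomorphic.

Let $\psi_i=\sum_m c_mt^{e_i+m}$ be the solution with $c_0=1$ which contains no $t^{e_l}$ with $l\ne i$. Its coefficients satisfy
$$\varphi_{-r}(e_i+m)\,c_m=\lambda c_{m-r}+\cdots, \tag{2}$$
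where the dots denote a combination of earlier $c$'s with coefficients independent of $\lambda$. By induction, $c_m$ is a polynomial in $\lambda$ of degree at most $m/r$. Moreover $c_{jr}$ has degree exactly $j$ as long as none of $e_i+r,\dots,e_i+jr$ is a root of $\varphi_{-r}$. If $e_i+jr$ were the first such root, the right side of (2) would be a polynomial of degree $j$ vanishing identically. Hence the $e_i$ are distinct modulo $r$.

It follows that $\psi_i=\sum_j\lambda^j\psi_{ij}$, where $\psi_{ij}$ has order $e_i+jr$ and $L\psi_{ij}=\psi_{i,j-1}$. The closed span $U$ of the $\psi_{ij}$ is preserved by $L$, and it is a lattice because $\sum e_i=r(r-1)/2$. Any lattice preserved by $L$ contains every $\psi_i$, by the first part of the proof. It therefore contains $U$, and so equals $U$. $\square$

An *adelic lattice* is a family $(U_a)_{a\in\mathbb C}$ of lattices, almost all equal to $\mathbb C[[x-a]]$. These are the points of Wilson's adelic grassmannian [W1]. We use the following theorem, with the two variables interchanged relative to Wilson's convention.

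**Theorem 2.2 [Wilson, W2]:** *There is a bijection between $\bigsqcup_n\mathcal C_n$ and the set of adelic lattices with these properties. The points at which $U_a\ne\mathbb C[[x-a]]$ are the eigenvalues of $X$. If $z$ is not an eigenvalue of $Z$, then*
$$\Psi(x,z):=e^{xz}\big(1-w(x-X)^{-1}(z-Z)^{-1}v\big)$$
*is the only function lying in every $U_a$ for which $e^{-xz}\Psi-1$ is a rational function of $x$ vanishing at infinity.*

If $X$ has distinct eigenvalues $x_i$, we may take $X$ diagonal, $v_i=w_i=1$ and $Z_{ij}=(x_j-x_i)^{-1}$ for $i\ne j$. The $x_i$ and $p_i:=Z_{ii}$ are then local coordinates on $\mathcal C_n$. Expanding $\Psi$ at $x_i$ gives
$$U_{x_i}=e^{p_it}\big(\mathbb Ct^{-1}+E_1\big),\qquad t=x-x_i. \tag{3}$$

Fix a point of $\mathcal C_n$, put $\tau:=\det(x-X)$, and let $\Omega\subset\mathbb C$ be an open set containing the roots of $\tau$. Let $\mathcal P$ be the ring of formal pseudodifferential operators whose coefficients are meromorphic on $\Omega$, with poles only at these roots. Let $\mathcal H\subset\mathcal P$ be the subring with holomorphic coefficients. Define
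$$K:=1-w(x-X)^{-1}(\partial-Z)^{-1}v\in\tau^{-1}\mathcal H,$$
so that $Ke^{xz}=\Psi$.

Suppose $P\in\tau^{-N}\mathcal H$ for some $N$, and $\vartheta$ is a linear functional vanishing on $U_a$. Then $e^{-az}\vartheta(Pe^{xz})$ is a well-defined element of $\mathbb C((z^{-1}))$. Let $\mathcal U$ be the set of such $P$ for which this series vanishes for all roots $a$ of $\tau$ and all $\vartheta$.

**Lemma 2.3:** *We have $\mathcal U=K\mathcal H$. A differential operator $L\in\mathcal P$ preserves every $U_a$, $a\in\Omega$, if and only if $LK\in K\mathcal H$.*

**Proof:** Right multiplication by $\partial^j$ and by $x$ acts on $Pe^{xz}$ as $z^j$ and as $\partial_z$. So $\mathcal U$ is stable under both. It is then stable under right multiplication by all of $\mathcal H$. Indeed, replacing a coefficient by a long Taylor polynomial at $a$ changes the series above by an arbitrarily high power of $z^{-1}$. Since $K\in\mathcal U$, we get $K\mathcal H\subset\mathcal U$.

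Given $P\in\mathcal U$, choose $M\in\mathcal H$, one coefficient at a time, so that $Q:=P-KM$ is polar. The coefficients of $Q$ lie in a finite-dimensional space of rational functions vanishing at infinity. On this space, membership in $\mathcal U$ is a linear system with coefficients polynomial in $z$. For generic $z\in\mathbb C$ the system has only the zero solution, by the uniqueness in Theorem 2.2. Hence $Q=0$.

If $L$ preserves the lattices, then $LK\in\mathcal U$. Conversely, suppose $LK\in K\mathcal H$, so that $L\mathcal U\subset\mathcal U$. Given $y\in U_a$, choose a differential operator $P\in\mathcal P$ whose symbol agrees with $e^{-z(x-a)}y$ to high order at $a$ and vanishes to high order at the other roots of $\tau$. Then $P\in\mathcal U$, and $LP\in\mathcal U$ gives $Ly\in U_a$. $\square$

## 3 The Vector Field $\xi$

To count zeros later, we introduce a parameter $\hbar$. Let $\mathcal M_n$ be the quotient by $GL_n$ of the set of $(X,Z,v,w,\hbar)$ such that
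$$ZX-XZ+\hbar I=vw$$
and $v$ is cyclic for the pair $X,Z$. We use the following standard facts [N, W2].

- The variety $\mathcal M_n$ is smooth and irreducible, and projective over the corresponding affine quotient.
- The function $\hbar$ is a submersion.
- The fiber over $\hbar=0$ is $\mathrm{Hilb}^n$, and $w=0$ on it.
- Every other fiber is identified with $\mathcal C_n$ by dividing $Z$ and $w$ by $\hbar$.

The functions $I_{ab}:=\hbar^{-1}wX^aZ^bv$ are therefore regular on $\mathcal M_n$. In the coordinates $x_i,p_i$ one has $w_i=\hbar$ and $Z_{ij}=\hbar/(x_j-x_i)$, so $I_{ab}$ restricts to $\sum_ix_i^ap_i^b$ on $\mathrm{Hilb}^n$. These power sums with $a+b\le n$ generate the regular functions on $\mathrm{Hilb}^n$. By induction on the degree, $\hbar$ and the $I_{ab}$ with $a+b\le n$ generate the regular functions on $\mathcal M_n$. Consequently:

$$\text{the map }(\hbar,I_{ab})_{a+b\le n}\text{ is proper.} \tag{4}$$

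This map is an immersion at points with $\hbar\ne0$ and at reduced subschemes in $\mathrm{Hilb}^n$.

Write operators in terms of $p:=\hbar\partial$. The rule $pf=fp+\hbar f'$ also makes sense when $\hbar=0$. Then
$$K=1-\hbar\kappa,\qquad \kappa:=\hbar^{-1}w(x-X)^{-1}(p-Z)^{-1}v=\sum_{a,b\ge0}I_{ab}\,x^{-a-1}p^{-b-1}.$$
Let $\mathcal M_n(\Omega)$ be the open set on which the eigenvalues of $X$ lie in $\Omega$. Let $L_0=\sigma(x,p)$ be a differential operator of order $r$, holomorphic on $\Omega$. We seek a polar differential operator $A$, an operator $B\in\mathcal H$, and a polar operator $\Xi$ of negative order, such that
$$(L_0+\hbar^2A)K-K(L_0+\hbar^2B)=-\hbar^2\,\Xi. \tag{5}$$
After division by $\hbar^2$ this reads
$$A-B+\Xi=\hbar^{-1}[L_0,\kappa]+\hbar(A\kappa-\kappa B). \tag{6}$$

The coefficient of $p^j$ on the right involves only the coefficients of $A$ and $B$ of index greater than $j$. Its holomorphic part determines $B_j$. Its polar part is $A_j$ if $j\ge0$ and $\Xi_j$ if $j<0$. So (6) has a unique solution.

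Holomorphic parts are given by Cauchy integrals, so the solution depends holomorphically on $L_0$ and on the point of $\mathcal M_n(\Omega)$, including at $\hbar=0$. The operators $A$ and $B$ have order at most $r-2$. Since $I_{a0}=\operatorname{tr}X^a$, for monic $L_0$ we have
$$A_{r-2}=r(\log\tau)''. \tag{7}$$

The main result of this section is

**Theorem 3.1:** *There is a unique holomorphic vector field $\xi=\xi_\sigma$ on $\mathcal M_n(\Omega)$ with $\xi(\hbar)=0$ and $\xi(\kappa)=\Xi$. On $\mathrm{Hilb}^n$ it is induced by the Hamiltonian vector field $-\sigma_p\partial_x+\sigma_x\partial_p$ of the plane.*

**Proof:** We first construct $\xi$ at a point where $\hbar\ne0$ and the eigenvalues of $X$ are distinct. We may take $\hbar=1$.

Let $U=\mathbb Ct^{-1}+E_1$. We claim that to any holomorphic differential operator one can add a polar differential operator of lower order, so that the sum is
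$$\alpha\partial+\beta t+(\text{an operator preserving }U),\qquad\alpha,\beta\in\mathbb C.$$
Consider separately the homogeneous components $t^j\varphi(D)$.

- If $j=0$ or $j\ge2$, the component preserves $U$.
- If $j=1$, it does so after subtracting $\varphi(-1)t$.
- If $j=-1$, it preserves $U$ when $\varphi(\pm1)=0$. This is achieved by adding multiples of $\partial$ and $t^{-1}$.
- If $j=-s\le-2$, it preserves $U$ when $\varphi$ vanishes at the $s$ points $-1,1,2,\dots,s-2,s$. This is achieved by adding $t^{-s}\tilde\varphi(D)$ with $\deg\tilde\varphi<s$. That operator is polar, while a nonzero holomorphic component of degree $-s$ has order at least $s$.

This proves the claim. Conjugating by $e^{p_it}$ gives the same statement for each lattice (3).

Apply this to $L_0$ at every $x_i$. The correction made at one point is holomorphic and of lower order at the others, so we may repeat the procedure, and it terminates. We obtain an operator $L$ with holomorphic part $L_0$ which, at each $x_i$, differs from some $\alpha_i\partial+\beta_i(x-x_i)$ by an operator preserving $U_{x_i}$.

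Let $\delta$ be the tangent vector with $\delta x_i=-\alpha_i$ and $\delta p_i=\beta_i$. Differentiating the condition $\Psi\in U_{x_i}$ and using (3), we find that $\delta\Psi-L\Psi\in U_{x_i}$. By Lemma 2.3, $\delta K=LK-KM$ for some $M\in\mathcal H$. Since $\delta K$ is polar of negative order, the uniqueness in (5) gives $\delta\kappa=\Xi$.

Thus the holomorphic functions given by the coefficients of $\Xi$ define a tangent vector on a dense open set. They therefore define a holomorphic vector field wherever the map (4) is an immersion. The remaining set has codimension two in $\mathcal M_n(\Omega)$, so the vector field extends across it.

At $\hbar=0$ we have $\kappa=\sum_i(x-x_i)^{-1}(p-p_i)^{-1}$, and $\Xi$ is the part of $\sigma_p\kappa_x-\sigma_x\kappa_p$ which is polar and of negative order. The terms containing $\sigma_{xp}$ cancel, leaving
$$\Xi=\sum_i\left(\frac{-\sigma_p(x_i,p_i)}{(x-x_i)^2(p-p_i)}+\frac{\sigma_x(x_i,p_i)}{(x-x_i)(p-p_i)^2}\right).$$
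This is the last assertion. $\square$

Theorem 1.2 is the case $\Omega=\mathbb C$, $\hbar=1$ of the next statement, together with (7).

**Theorem 3.2:** *Fix $\hbar\ne0$, and let $L_0$ be monic of order $r\ge2$ and holomorphic on $\Omega$. The assignment $L=L_0+\hbar^2A$ is a bijection from the zeros of $\xi$ over $\hbar$, for all $n$, to the monodromy-free operators on $\Omega$ with finitely many poles and holomorphic part $L_0$.*

**Proof:** If $\xi$ vanishes at a point, then $\Xi=0$ there, so $LK\in K\mathcal H$. By Lemmas 2.3 and 2.1, $L$ is monodromy-free and determines the lattices. Hence it determines the point.

Conversely, let $L$ be monodromy-free. Lemma 2.1 gives an adelic lattice preserved by $L$, and Theorem 2.2 gives a point of some $\mathcal M_n(\Omega)$. By Lemma 2.3, $LK=KM$ with $M\in\mathcal H$. The uniqueness in (5) shows that $L=L_0+\hbar^2A$ and $\Xi=0$. Since the map (4) is an immersion at this point, $\xi$ vanishes there. $\square$

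**Note:** Equation (5) is invariant under rescaling of $x$ and $p$. Hence the map
$$(X,Z,v,w,\hbar)\mapsto(sX,\,s'Z,\,v,\,ss'w,\,ss'\hbar) \tag{8}$$
takes the zeros of $\xi_\sigma$ to those of $\xi_{\sigma(x/s,\,p/s')}$. Multiplying $\sigma$ by a nonzero constant does not change the zeros.

## 4 Counting

A zero of $\xi_\sigma$ on $\mathrm{Hilb}^n$ is a subscheme invariant under the Hamiltonian flow of $\sigma$. It is therefore supported at critical points of $\sigma$.

**Lemma 4.1:** *At a nondegenerate critical point of $\sigma$ there are exactly $\pi_1(m)$ invariant subschemes of length $m$, and each is a simple zero of $\xi_\sigma$.*

**Proof:** In suitable linear coordinates centered at the point, the linear part of the Hamiltonian vector field is a nonzero multiple of $x\partial_x-p\partial_p$. The corresponding torus acts on the tangent space to $\mathrm{Hilb}^m$ at a monomial ideal with weights equal to plus and minus the hook lengths of the partition [N]. These weights are nonzero.

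Each component of the fixed locus is projective and invariant under the full two-dimensional torus, so it contains a monomial ideal. Hence the linear field has exactly $\pi_1(m)$ zeros, all simple.

After a dilation, the given field is as close as we please to its linear part. The subschemes supported at the point form a compact set, so the implicit function theorem gives the result. $\square$

Consequently, if $\sigma$ has $\mu$ critical points, all nondegenerate, then $\xi_\sigma$ has exactly $\pi_\mu(n)$ zeros on $\mathrm{Hilb}^n$, all simple.

**Proof of Theorem 1.3:** Let $\Lambda$ be the affine space of polynomials of the form $\sigma_0$ plus terms of lower weight. Let $\mathcal Z\subset\mathcal M_n\times\Lambda$ be the zero locus of $\xi$. We claim that the map $\mathcal Z\to\mathbb C\times\Lambda$ given by $(\hbar,\sigma)$ is proper.

If not, then by (4) there is a sequence in $\mathcal Z$ along which $\hbar$ and $\sigma$ are bounded, while
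$$\rho:=\max_{1\le a+b\le n}|I_{ab}|^{1/(a\alpha+b\beta)}\to\infty .$$
Here $\alpha,\beta$ are the weights of $x,p$. Apply (8) with $s=\rho^{-\alpha}$ and $s'=\rho^{-\beta}$. The new sequence has $\rho=1$ and $\hbar\to0$, and its symbols, suitably normalized, tend to $\sigma_0$. By (4), a subsequence converges to a zero of $\xi_{\sigma_0}$ on $\mathrm{Hilb}^n$ with $\rho=1$. But such a zero is supported at the origin, where $\rho=0$. This proves the claim.

For $\hbar\ne0$ the fibers of $\mathcal Z$ are compact analytic subsets of the affine variety $\mathcal C_n$, hence finite. In a proper family of holomorphic vector fields, the total multiplicity of the zeros is locally constant on the set of parameters where the zeros are isolated. It is therefore constant on the connected set $\mathbb C^*\times\Lambda$.

To compute it, choose $\sigma\in\Lambda$ with nondegenerate critical points. This can be done by adding a generic linear function, and the number of critical points is $\mu$. At $(0,\sigma)$ there are $\pi_\mu(n)$ simple zeros by Lemma 4.1, so the same is true at all nearby parameters. Thus the total multiplicity is $\pi_\mu(n)$, and the zeros are generically simple. By (8), both statements hold with $\hbar=1$. Theorem 1.2 completes the proof. $\square$

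## 5 Singular Points

Our aim now is to prove Theorem 1.4. Write $u=V+G$, where $G$ is the term containing the sum over $i$. Put $\zeta:=x^h$ in case 1, and $\zeta:=\wp(x)$ and $h:=2$ in case 2.

The *singular points* are $\zeta=0$ in case 1 and the half-periods in case 2. Let $\Sigma$ be the $\zeta$-line with the singular points removed. A branch of $x$ is a local coordinate near each point of $\Sigma$, and being monodromy-free does not depend on the branch. A solution is a point of the affine variety $\mathrm{Sym}^n\Sigma$. In case 1,
$$x^2G=\sum_i\left(\frac{2h^2\zeta^2}{(\zeta-\zeta_i)^2}-\frac{2h(h-1)\zeta}{\zeta-\zeta_i}\right). \tag{9}$$

We use the criterion of [DG]: the operator $\partial^2-u$ is monodromy-free at $t=0$ if and only if, for some integer $m\ge0$,
$$u=m(m+1)t^{-2}+\sum_{j\ge0}c_jt^j,\qquad c_1=c_3=\cdots=c_{2m-1}=0. \tag{10}$$

The first two lemmas will prevent poles from leaving $\Sigma$.

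**Lemma 5.1:** *Suppose that $1\le m\le n$, that all $\zeta_i\ne0$, and that*
$$u=\ell(\ell+1)x^{-2}-2\partial^2\sum_{i=1}^m\log(x^h-\zeta_i)$$
*is monodromy-free for $x\ne0$. Then $\ell$ is not admissible.*

**Proof:** In the variable $\zeta$, the equation $\psi''=u\psi$ is Fuchsian on the sphere and has trivial monodromy at each $\zeta_i$. Its solutions behave like $\zeta^{(1/2\pm\nu)/h}$ at $0$ and like $\zeta^{(1/2\pm\nu')/h}$ at $\infty$. Here $\nu=\ell+\frac12$, and $\nu'^2=\nu^2+2hm$ by (9).

The monodromies along a small and a large circle are conjugate. So $\nu'=\pm\nu+hj$ for some integer $j$. Then $j\ne0$ and $\pm\nu=m/j-hj/2$.

It remains to exclude the case $h=2$, $\ell\in\mathbb Z$. Then $u$ is even and rational, so by (10) it is monodromy-free at $0$ as well. By [DG] and [AM],
$$u=-2\partial^2\log\theta_k(x+t_1,t_3,\dots,t_{2k-1}),$$
where $\theta_k$ is an Adler–Moser polynomial. The parameters are determined by $u$, and $x\mapsto-x$ changes their signs. They must therefore vanish. Then $u$ has no pole other than $0$, which is a contradiction. $\square$

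Let $\varrho(x)$ be $|x|$ in case 1, and the distance from $x$ to the nearest half-period in case 2.

**Lemma 5.2:** *For each small $\varepsilon>0$ there is a constant $C$, independent of $V$, with the following property. Let $x_0$ be a pole of $G$ for a solution $V+G$. If $|V'(x)-V'(x_0)|\le\frac12|V'(x_0)|$ on the disc $|x-x_0|\le\varepsilon\varrho(x_0)$, then $\varrho(x_0)^3|V'(x_0)|\le C$.*

**Proof:** The disc contains at most $n$ poles. So it contains a circle about $x_0$ whose distance from every pole, and from the boundary of the disc, is at least a fixed multiple of $\varepsilon\varrho(x_0)$. On this circle $\varrho(x_0)^2|G|$ is bounded by a constant. This follows from (9) in case 1, and from the double pole of $\wp$ in case 2.

By (10), $u^2$ has no residues. Integrating around the circle gives
$$-\oint G^2\,dx=2\oint VG\,dx=8\pi i\sum V'(x_i),$$
where the sum is over the enclosed poles. The left side is $O(\varrho(x_0)^{-3})$, and the sum has absolute value at least $\frac12|V'(x_0)|$. $\square$

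The third lemma controls the matrix $Z$.

**Lemma 5.3:** *Let $V$ range over a bounded set of holomorphic functions on $\Omega$, and let $|\hbar|\le1$. The zeros of $\xi_{p^2-V}$ for which the eigenvalues of $X$ lie in a fixed compact subset of $\Omega$ form a relatively compact subset of $\mathcal M_n(\Omega)$.*

**Proof:** The functions $I_{a0}$ are bounded on this set. If the assertion fails, then by (4) there is a sequence along which $\rho:=\max|I_{ab}|^{1/b}\to\infty$, the maximum being over $b\ge1$ and $a+b\le n$. Apply (8) with $s=1$ and $s'=\rho^{-1}$. A subsequence then converges to a zero of $\xi_{p^2}$ on $\mathrm{Hilb}^n$ with $\rho=1$. But such a zero is supported on the line $p=0$, where $\rho=0$. $\square$

**Proof of Theorem 1.4:** Let $\mathcal B$ be the space of those $V$, of the given form, for which no coefficient $\ell(\ell+1)$ at a singular point occurs in a monodromy-free potential of the kind in Lemma 5.1. In case 1 we fix $h$ and $\deg f=d$. By that lemma, the excluded coefficients form a closed discrete subset of $\mathbb C$. So $\mathcal B$ is a connected manifold, and it contains every $V$ in the statement. Let $\mathcal Z\subset\mathcal B\times\mathrm{Sym}^n\Sigma$ be the set of solutions.

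*The set $\mathcal Z$ is analytic, of dimension at least $\dim\mathcal B$ at every point.* Given a divisor on $\Sigma$, choose disjoint discs $\Omega_j$ about its points, with multiplicities $n_j$. For nearby divisors we can write
$$u=V_j-2\partial^2\log\tau_j\quad\text{on }\Omega_j.$$
Here $\tau_j$ is a monic polynomial in $x$ of degree $n_j$. The function $V_j$ is holomorphic on $\Omega_j$ and depends holomorphically on $V$ and on all the $\tau$'s.

By Theorem 3.2 and (7), the solutions correspond bijectively to the common zeros of the fields $\xi_{p^2-V_j}$ on an open subset of $\mathcal B\times\prod_j\mathcal C_{n_j}$. These are $2n$ equations on a manifold of dimension $\dim\mathcal B+2n$. By Lemma 5.3 the map from this zero set to the chosen neighborhood in $\mathcal B\times\mathrm{Sym}^n\Sigma$ is proper. It is also injective, and the assertion follows.

*The map $\mathcal Z\to\mathcal B$ is proper.* Take a sequence of solutions with $V$ converging in $\mathcal B$. In case 1, the function $x^3V'=h\zeta f'-2f$ is a polynomial of degree $d$ in $\zeta$. Lemma 5.2 therefore shows that the $\zeta_i$ are bounded.

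Suppose next that some poles approach a singular point, which we take to be $x=0$. Let $x_1$ be the pole nearest to it (in case 1, the one with $|\zeta_1|$ least). Along a subsequence, $x_1^2u(x_1x)$ converges to a potential of the form in Lemma 5.1, with $m\ge1$. The limit is monodromy-free for $x\ne0$, since its monodromy along a circle is a limit of trivial monodromies and its poles are double. This contradicts the definition of $\mathcal B$.

The fibers of $\mathcal Z\to\mathcal B$ are thus compact analytic subsets of an affine variety, hence finite. It follows that $\mathcal Z$ is a finite branched covering of $\mathcal B$. The multiplicity of a solution is the number of sheets which meet there.

*The number of sheets.* Choose $V$ with nonzero coefficients at the singular points and with nondegenerate critical points on $\Sigma$. Their number $\chi$ is $d$ in case 1. In case 2, $V'$ is odd and has four triple poles, so $\chi=6$. In both cases a generic $V$ has the required properties.

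Consider the solutions with $V$ replaced by $\hbar^{-2}V$, that is, the operators $p^2-V-\hbar^2G$. Outside any neighborhood of the critical points, $\varrho^3|V'|$ is bounded below and $\varrho\,|V''/V'|$ is bounded above. By Lemma 5.2, all poles tend to critical points of $V$ as $\hbar\to0$.

Take the $\Omega_j$ to be discs about these $\chi$ points, and fix $n_1+\cdots+n_\chi=n$. The solutions with $n_j$ poles in $\Omega_j$ are the zeros of a holomorphic vector field on the fiber product of the $\mathcal M_{n_j}(\Omega_j)$ over the $\hbar$-line. At $\hbar=0$ this field is induced by $p^2-V$ on each factor, so by Lemma 4.1 it has $\prod_j\pi_1(n_j)$ zeros, all simple. By Lemma 5.3, the zeros for small $\hbar$ are exactly the deformations of these.

Summing over $(n_j)$ gives $\pi_\chi(n)$ solutions. The same argument applies to all nearby $V$, so $\pi_\chi(n)$ is the number of sheets. $\square$

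## 6 Discussion

### 6.1 Examples

For $r=2$ and distinct poles, (10) reduces to the locus equations
$$V'(x_i)=4\sum_{j\ne i}(x_i-x_j)^{-3},$$
which go back to [AMM] when $V=0$. Take $V=\frac13x^3-cx$ and $n=2$, and write $x_{1,2}=m\pm\delta$. The equations become $\delta^2=c-m^2$ and
$$4m(c-m^2)^2=1 .$$
There are five solutions, and $\pi_2(2)=5$.

For $V=x^2$ we have $\mu=1$. The Wronskians of Hermite polynomials supply one potential for each partition of $n$, which is the whole count. This recovers the second half of Theorem 1.1.

By Theorem 1.4, the numbers of even elliptic finite-gap potentials with given integers $\ell_a$ and $n$ further pairs of poles are
$$1,\ 6,\ 27,\ 98,\ 315,\ 918,\ \dots$$
Counted with multiplicity, they depend neither on the $\ell_a$ nor on the period lattice.

### 6.2 Darboux Transformations

A rational Darboux transformation of $\partial^2-u$ requires a rational solution of $y'+y^2=u-\lambda$. There is none if $u$ grows like an odd power of $x$. Thus, for $V$ of odd degree $d\ge3$ and $n\ge1$, none of the $\pi_{d-1}(n)$ potentials of Theorem 1.3 can be reached by a chain of such transformations.

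The generalized Airy operator
$$L_0=\partial^r-a_{r-2}\partial^{r-2}-\cdots-a_1\partial-x$$
has $\mu=0$. So $L_0$ is the only monodromy-free operator with polynomial part $L_0$. This explains why the constructions of [KR] and [BHY] must transform polynomials in $L_0$ of degree at least two in order to produce poles. The resulting operators are monodromy-free and so are covered by Theorem 1.2. Their leading forms $(p^r-x)^k$ have nonisolated critical points, so Theorem 1.3 does not apply to them.

### 6.3 General Remarks

Theorem 1.2 holds for every polynomial part, but we have described the zeros of $\xi$ only when the leading form has an isolated critical point. Otherwise the zero locus can have positive dimension, as it does for $L_0=\partial^2$. It would be interesting to know whether such components always come from a commutative ring of operators.

We have allowed poles to coincide, and this cannot be avoided in general, since many Wronskians of Hermite polynomials have a multiple root at the origin. We have not proved that the poles are distinct for generic parameters in the other cases. Finally, Theorem 1.4 is proved only in order two. The local results of Section 3 hold in every order, and what is missing for an extension is an analogue of Lemmas 5.1 and 5.2.
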